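\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ConicThm}{Conic Structure Theorem}
\newtheorem*{StratThm}{Lipschitz Stratification Theorem}
\theoremstyle{remark}
\newtheorem*{note*}{Note}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Symplectic equisingularity]{Symplectic Equisingularity:\\
Neighborhoods of Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative Darboux theorem for arbitrary compact subanalytic
sets, with the diffeomorphism replaced by a symplectic homeomorphism
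that is smooth away from the singular points. We also show that, up to
symplectic homeomorphism, a subanalytic lagrangian is locally a product
along the strata of a stratification, and that a bounded subanalytic
family of lagrangians contains only finitely many types. The first and
last statements are false for bi-Lipschitz maps.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Suppose that a path of symplectic forms $\omega_t$ has a constant
pullback to a compact submanifold $N$. Then $\omega_1$ is pulled back
to $\omega_0$ by a diffeomorphism that is defined near $N$ and fixes
$N$ pointwise. This is the relative Darboux theorem of Weinstein and
Givental (see \cite{We,AG}). It is the reason why lagrangian
submanifolds have no local invariants.

Many lagrangians, however, are not manifolds. Characteristic varieties,
special fibers of integrable systems, and composites of canonical
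relations are usually singular, and for singular sets the theorem
fails. For a complex plane curve with Milnor number $\mu$ and Tjurina
number $\tau$, the symplectic forms have $\mu-\tau$ moduli, although all
of them vanish on the curve (\cite{Var,Gi}). Arnold found in \cite{Ar}
that even an ordinary cusp can sit in symplectic $4$-space in
inequivalent ways.

Earlier work recovers a theorem by imposing conditions on the
singularities. Givental treats quasi-homogeneous lagrangian varieties in
\cite{Gi}. Domitrz, Janeczko and Zhitomirskii treat general
quasi-homogeneous sets in \cite{DJZ}, where the pullback of the form is
replaced by a finer invariant, its algebraic restriction. A neighborhood
theorem for arboreal lagrangians is proved in \cite{AEN}. Likewise,
Sevenheck and van Straten show in \cite{SvS} that a lagrangian variety
splits off a smooth factor wherever its embedding dimension is not
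maximal, and they obtain a product structure along strata by assuming
that this happens often enough.

Ordinary singularity theory also has moduli, and there one does not
need to restrict the singularities. It is enough to use homeomorphisms
as equivalences. Every algebraic set is then locally a product along
strata, and every algebraic family has finitely many types
(\cite{Th,Ha,Ve}). By results of Mostowski and Parusi\'nski
(\cite{Mos,Pa}), the homeomorphisms may even be taken bi-Lipschitz. These
maps take no account of a symplectic form. On the other hand, symplectic
geometry has its own homeomorphisms, the uniform limits of
symplectomorphisms, and these are quite rigid: they preserve coisotropic
submanifolds with smooth image, together with their characteristic
foliations (\cite{HLS}).

This leads to the equisingularity problem of symplectic geometry: do the
moduli of lagrangian singularities survive when symplectic
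homeomorphisms are allowed? We have not seen the question stated as a
formal conjecture, and we know of no earlier answer to it. We show here
that they do not survive, in any dimension and for any subanalytic
singularity.

Our results all come from one extension theorem, Theorem
\ref{thm:extension}. It says that a Lipschitz isotopy of a compact
subanalytic set, if it preserves the symplectic areas of small loops,
extends to an isotopy of a neighborhood by symplectic homeomorphisms.
The proof is Moser's path method (\cite{Mo}), with a primitive built by
Whitney's extension formula (\cite{Wh}). The resulting vector field
cannot in general be Lipschitz. The main point is that it satisfies a
Lipschitz estimate \emph{centered} at each point of the singular set,
which we deduce from Valette's conic structure theorem (\cite{Val}). As
with Verdier's rugose vector fields (\cite{Ve}), such an estimate is
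enough to produce a flow. The applications are of two kinds.

\subsection*{Normal forms}

The relative Darboux theorem holds for every compact subanalytic set,
lagrangian or not, with a symplectic homeomorphism that fixes the set
pointwise and is smooth off its singular locus (Theorem
\ref{thm:darboux}). Moreover, every compact subanalytic isotropic set has
a stratification along which it is symplectically a product (Theorem
\ref{thm:product}).

\subsection*{Families}

A bounded subanalytic family of compact isotropic sets has only finitely
many types of symplectic neighborhoods (Theorem \ref{thm:finite}). In
particular, there are finitely many types of algebraic lagrangian
singularities of given dimension and degree. Here the symplectic theory
differs from the ordinary one: both finiteness and the Darboux theorem
fail for bi-Lipschitz maps, already in the plane (Proposition
\ref{prop:sharp}). For complex varieties, all our statements refer to the
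real part of the holomorphic symplectic form.

\section{Tame sets}

Throughout, $M$ is a real analytic manifold, which we realize as a closed
analytic submanifold of some $\R^m$. Distances and Lipschitz constants
always refer to the euclidean distance of $\R^m$, also for maps defined
on subsets. Differential forms are $C^\infty$ unless we say otherwise.
Paths and loops are always assumed to be Lipschitz. We refer to
\cite{DM} for the basic properties of subanalytic sets.

\begin{defn}
A \textbf{contraction} of a set $N\subset\R^m$ at $s\in N$, with constant
$C$, is a family of maps $r_\tau:U\to N$, $0\le\tau\le1$, defined on a
neighborhood $U$ of $s$ in $N$, such that $r_0(y)=s$, $r_1(y)=y$, and
\begin{align}
|r_\tau(y)-r_\tau(y')|&\le C\,|y-y'|,\label{eq:r1}\\
|r_\tau(y)-r_{\tau'}(y)|&\le C\,|y-s|\,|\tau-\tau'|.\label{eq:r2}
\end{align}
A compact set is \textbf{tame} if it has a contraction at each of its
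points. The constant and the neighborhood may depend on the point.
\end{defn}

A $K$-bi-Lipschitz map transports a contraction with constant $C$ to one
with constant $K^2C$. By \eqref{eq:r2}, we have $|r_\tau(y)-s|\le
C|y-s|$. Hence, by compactness, for a tame set $N$ and any
$\varepsilon>0$ there is a $\delta>0$ such that
\begin{enumerate}
\item[(a)] two points of $N$ at distance less than $\delta$ are joined by
a path in $N$ of diameter less than $\varepsilon$,
\item[(b)] a loop in $N$ of diameter less than $\delta$ is null-homotopic
in a subset of $N$ of diameter less than $\varepsilon$.
\end{enumerate}

Our supply of tame sets comes from the following result of Valette
(\cite{Val}).

\begin{ConicThm}
Let $N\subset\R^m$ be subanalytic and let $s\in N$. For small
$\varepsilon>0$, there is a Lipschitz homeomorphism $h$ from the straight
cone with vertex $s$ over $N\cap\{|y-s|=\varepsilon\}$ onto
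$N\cap\{|y-s|\le\varepsilon\}$ that preserves the distance to $s$ and for
which
\[
r_\tau(y)=h\big(s+\tau(h^{-1}(y)-s)\big)
\]
is a Lipschitz function of $(y,\tau)$.
\end{ConicThm}

The last assertion gives \eqref{eq:r1}, and the two properties of $h$
give \eqref{eq:r2}. Thus every compact subanalytic set is tame.

For a closed subanalytic set $N\subset M$, we write $N_{\reg}$ for the set
of points near which $N$ is a smooth submanifold, of any dimension. Its
complement in $N$ is the \textbf{singular locus}. We say that a form
\textbf{vanishes on} $N$ if its pullback to $N_{\reg}$ is zero, and that
$N$ is \textbf{isotropic} if the symplectic form vanishes on it.

\begin{note*}
Let $u$ be a Lipschitz map from a cube to a finite disjoint union of
submanifolds. At almost every point, $du$ takes its values in the tangent
space of the submanifold containing the image point. Indeed, if $g$ is a
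local defining function of one of these submanifolds $S$, then $g\circ u$
vanishes on $u^{-1}(S)$, and the derivative of a Lipschitz function is
zero almost everywhere on its zero set.
\end{note*}

\begin{prop}\label{prop:loops}
Let $N\subset M$ be compact and subanalytic, and let $\eta$ be a closed
$2$-form that vanishes on $N$. Then:

1. $u^*\eta=0$ almost everywhere, for every Lipschitz map
$u:[0,1]^2\to N$,

2. if $\eta=d\beta$ on an open set $V\subset M$, then $\int_c\beta=0$ for
every loop $c$ that is null-homotopic in $N\cap V$.
\end{prop}

\begin{proof}
Choose a Whitney stratification of $N$. The strata that are open in $N$
lie in $N_{\reg}$, and their union is dense. By Whitney's condition (a),
$\eta$ pulls back to zero on every stratum. The first statement now
follows from the Note.

If $c$ is a loop in $N$ close enough to a point $s\in N\cap V$, then
$r_\tau\circ c$ is a Lipschitz homotopy in $N\cap V$ from a point to $c$.
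Stokes' formula and the first statement give $\int_c\beta=0$. Therefore,
on a neighborhood of $s$ in $N$, the integrals of $\beta$ along paths are
the increments of a function. This function is unique up to a locally
constant one. The usual subdivision of a homotopy into small squares
yields the second statement.
\end{proof}

In particular, $\eta$ vanishes on every submanifold and on every compact
subanalytic set contained in $N$.

The next lemma contains the estimate on which the rest of the paper is
based.

\begin{lem}\label{lem:horn}
Let $r_\tau:U\to N$ be a contraction at $s$ with constant $C$, whose
image lies in an open ball $B\subset\R^m$. Let $\theta$ be a $1$-form on
$B$ that is Lipschitz with constant $L$, and let $f(y)$ be the integral of
$\theta$ along the path $\tau\mapsto r_\tau(y)$. Then, for $y,y'\in U$,
\[
\big|f(y')-f(y)-\theta_s(y'-y)\big|
\le(2C^2+1)\,L\,|y-y'|\,\big(|y-s|+|y'-s|\big).
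\]
\end{lem}

\begin{proof}
Put $R=|y-s|+|y'-s|$, and consider the ruled surface
\[
u(\tau,\sigma)=(1-\sigma)\,r_\tau(y)+\sigma\,r_\tau(y'),
\qquad 0\le\tau,\sigma\le1 .
\]
It lies in $B$, and almost everywhere we have $|\partial_\sigma u|\le
C|y-y'|$ and $|\partial_\tau u|\le CR$. Its boundary consists of the two
paths that define $f(y)$ and $f(y')$, together with the segment
$[y,y']$. If $\theta$ is smooth, then $|d\theta(a,b)|\le2L|a||b|$, and
Stokes' formula gives
\[
\Big|f(y')-f(y)-\int_{[y,y']}\theta\Big|\le2C^2L\,|y-y'|\,R .
\]
By mollification, the same inequality holds for Lipschitz $\theta$. It
remains to observe that $|\theta-\theta_s|\le LR$ on the segment.
\end{proof}

\begin{note*}
On a manifold, the remainder in Taylor's formula is $O(|y-y'|^2)$. No such
bound is available here. Take for $N$ two tangent arcs in the plane, for
$\theta$ a primitive of the area form, and for $y,y'$ facing points on the
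two arcs. The remainder is then essentially the area of the horn between
the arcs, which is comparable to its width times its length.
\end{note*}

\section{Isotopies}

\subsection{Definitions}

A homeomorphism between open subsets of symplectic manifolds is a
\textbf{symplectic homeomorphism} if both it and its inverse are, near each
point, uniform limits of smooth symplectic embeddings. Such maps are
closed under composition.

\begin{defn}
Let $N\subset(M,\omega)$ and $N'\subset(M',\omega')$ be closed sets. An
\textbf{equivalence}
\[
\varphi:(M,\omega,N)\longrightarrow(M',\omega',N')
\]
is a symplectic homeomorphism from a neighborhood of $N$ to a neighborhood
of $N'$ that maps $N$ onto $N'$ and is a smooth symplectomorphism on the
complement of $N$. Equivalences of germs at a point are defined in the
same way.
\end{defn}

\begin{defn}
A \textbf{Lipschitz isotopy} of a compact set $N\subset M$ is a family of
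maps $\psi_t:N\to M$, $0\le t\le1$, starting at the inclusion, whose
velocity $\dot\psi_t(y)$ exists, is continuous in $(y,t)$, and satisfies
\begin{equation}\label{eq:lip}
|\dot\psi_t(y)-\dot\psi_t(y')|\le L\,|\psi_t(y)-\psi_t(y')|
\end{equation}
for some constant $L$. We put $N_t=\psi_t(N)$, and we call the union of
the sets $N_t\times\{t\}$ the \textbf{trace} of the isotopy.
\end{defn}

The componentwise formula
\[
v_t^i(x)=\min_{y\in N}\big(\dot\psi_t^i(y)+L\,|x-\psi_t(y)|\big)
\]
defines a vector field on $\R^m$ that is continuous in $(x,t)$, uniformly
Lipschitz in $x$, and satisfies $v_t\circ\psi_t=\dot\psi_t$. Its flow
extends $\psi_t$ to a family of homeomorphisms of $\R^m$, all of which are
$K$-bi-Lipschitz for one constant $K\ge1$. We denote them again by
$\psi_t$. They need not preserve $M$.

Now let $\omega_t$ be a smooth path of symplectic forms on $M$. We pull
these forms back to a tubular neighborhood $O$ of $M$ in $\R^m$, where they
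are still closed. The $\omega_t$-\textbf{area} of a loop contained in a
ball $B\subset O$ is the integral over it of a primitive of
$\omega_t|_B$. It depends neither on the primitive nor on the ball.

\begin{defn}\label{def:area}
A Lipschitz isotopy is \textbf{area preserving} for the path $\omega_t$ if
there is an $\varepsilon>0$ such that, for every loop $c$ in $N$ of
diameter less than $\varepsilon$, the $\omega_t$-area of $\psi_t\circ c$
is defined and independent of $t$.
\end{defn}

\subsection{Examples}\label{sub:examples}

\subsubsection*{Constant isotopies}

Let $N$ be compact and subanalytic, and suppose that $\omega_t-\omega_0$
vanishes on $N$ for all $t$. Then the constant isotopy is area
preserving, by property (b) and Proposition \ref{prop:loops}.

\subsubsection*{Isotropic isotopies}

Suppose that each $N_t$ is subanalytic and isotropic for $\omega_t$. If $c$
is small enough, then, by (b), every $\psi_t\circ c$ is null-homotopic in
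the intersection of $N_t$ with a ball contained in $O$. By Proposition
\ref{prop:loops}, all the areas are zero. So every such Lipschitz isotopy
is area preserving.

\subsubsection*{Stratified flows}

Nonconstant Lipschitz isotopies will be obtained from the following form
of the theorem of Mostowski and Parusi\'nski (\cite{Mos} and
\cite[Section 1]{Pa}).

\begin{StratThm}
A compact subanalytic subset $Y$ of a euclidean space has a finite
stratification by subanalytic submanifolds, compatible with any given
finite family of subanalytic subsets, with the following property. Every
compactly supported smooth vector field on a stratum extends to a
Lipschitz vector field on $Y$ that is tangent to all the strata.
\end{StratThm}

A Lipschitz vector field on $Y$ tangent to the strata has a complete flow
that preserves each stratum. To see this, extend it to a Lipschitz field
on the ambient space. By uniqueness, the set of times that a trajectory
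spends in a given stratum is open, while the set of times that it spends in
$Y$ is closed.

\subsection{Extension}

In this subsection, $N\subset M$ is tame and $\psi_t$ is an area preserving
Lipschitz isotopy. We write
\[
\alpha_t=\iota_{v_t}\omega_t ,
\]
which is a $1$-form on $O$, locally Lipschitz uniformly in $t$. Fix
$\rho>0$ such that all closed balls of radius $\rho$ centered on some $N_t$
lie in $O$. We may assume that the number $\varepsilon$ of Definition
\ref{def:area} satisfies $K\varepsilon<\rho/4$.

\begin{lem}\label{lem:periods}
Let $c$ be a loop in $N$ of diameter less than $\varepsilon$, and let
$\beta$ be a primitive of $\dot\omega_t$ on an open ball $B\subset O$ that
contains $\psi_t\circ c$. Then
\[
\int_{\psi_t\circ c}(\beta+\alpha_t)=0 .
\]
\end{lem}

\begin{proof}
Choose primitives $\lambda_u$ of $\omega_u$ on $B$ that depend smoothly on
$u$. Since $\beta-\dot\lambda_t$ is exact, we may take
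$\beta=\dot\lambda_t$. For $t'$ near $t$, Stokes' formula on the cylinder
swept out by the loop in $B\times[0,1]$ gives
\[
0=\int_{\psi_{t'}\circ c}\lambda_{t'}-\int_{\psi_t\circ c}\lambda_t
=\int_t^{t'}\Big(\int_{\psi_u\circ c}(\dot\lambda_u+\alpha_u)\Big)\,du .
\]
The inner integral is continuous in $u$, because the forms and the loops
vary continuously in the uniform norm and the loops have a common Lipschitz
constant. Hence it vanishes at $u=t$.
\end{proof}

We now construct the primitive needed in Moser's argument. A family of
forms will be called \textbf{smooth in} $x$ if its $x$-derivatives of all
orders exist and are continuous in $(x,t)$.

\begin{prop}\label{prop:gamma}
On a neighborhood $W$ of the trace in $\R^m\times[0,1]$, there is a family
of $1$-forms $\gamma_t$, continuous in $(x,t)$, with the following
properties:

1. locally on $W$, we have $\gamma_t=dF_t-\beta_t$, where $\beta_t$ is a
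primitive of $\dot\omega_t$ that is smooth in $x$, and where $F_t$ and
$dF_t$ are continuous in $(x,t)$,

2. $\gamma_t$ is smooth in $x$ off the trace,

3. for each $s\in N$, there is a constant $C_s$ such that
\[
\big|\gamma_t(x)-\alpha_t(\psi_t(s))\big|\le C_s\,|x-\psi_t(s)|
\]
for all $t$ and all $x$ with $|x-\psi_t(s)|<1/C_s$.
\end{prop}

\begin{proof}
\underline{First step}: a moving partition of unity. Put
$\ell(x)=\dist(x,N)/(8K^2)$. Choose a maximal family of points
$c_j\notin N$ for which the balls $B(c_j,\ell_j/4)$ are disjoint, where
$\ell_j=\ell(c_j)$. By maximality, the balls $B(c_j,\ell_j)$ cover
$\R^m\setminus N$. A comparison of volumes shows that the balls
\[
B_j=B(c_j,2K^2\ell_j)=B\big(c_j,\dist(c_j,N)/4\big)
\]
are locally finite off $N$ and have bounded overlap. Consequently, the
balls $B(\psi_t(c_j),K\ell_j)$ cover $\R^m\setminus N_t$, and their doubles
are contained in the sets $\psi_t(B_j)$.

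Take a smooth function $\chi\ge0$ that equals $1$ on $B(0,1)$ and is
supported in $B(0,2)$. Dividing the functions
$\chi\big((x-\psi_t(c_j))/(K\ell_j)\big)$ by their sum, we obtain a
partition of unity $\phi_{j,t}$ on $\R^m\setminus N_t$ that is smooth in
$x$. Let $y_j$ be a point of $N$ nearest to $c_j$, and put
$z_j=\psi_t(y_j)$. We call $j$ active at $x$ if $x$ lies in the support of
$\phi_{j,t}$. The number of active indices is bounded, and each of them
satisfies
\begin{equation}\label{eq:whitney}
|x-z_j|\le C\,D,\qquad|d\phi_{j,t}(x)|\le C/D,
\qquad\text{where }D=\dist(x,N_t).
\end{equation}
Here $C$ depends only on $K$ and $m$.

\underline{Second step}: the formula. Call a path in $N$ short if its
diameter is less than $\varepsilon/3$. By (a), there is a positive
$\delta\le\varepsilon$ such that points of $N$ at distance less than
$\delta$ are joined by a short path. Fix $s\in N$ and $t$, and put
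$z=\psi_t(s)$. Let $\beta$ be the primitive of $\dot\omega_t$ on
$B(z,\rho)$ given by the radial homotopy formula centered at $z$, and put
$\theta=\beta+\alpha_t$. For $y\in N\cap B(s,\delta/2)$, define
\[
f(y)=\int_{\psi_t\circ c}\theta,
\]
where $c$ is a short path from $s$ to $y$. A loop made of at most three
short paths has diameter less than $\varepsilon$. So Lemma
\ref{lem:periods} shows that $f$ is well defined and that
\begin{equation}\label{eq:increment}
f(y')-f(y)=\int_{\psi_t\circ c}\theta
\quad\text{for every short path $c$ from $y$ to $y'$.}
\end{equation}

By \eqref{eq:whitney}, there is a positive $\delta'<\delta/(2K)$,
independent of $s$ and $t$, such that $|y_j-s|<\delta/2$ whenever $j$ is
active at a point of $B(z,\delta')$. On this ball, we define a function $F$
by $F(\psi_t(y))=f(y)$ on $N_t$, and by
\begin{equation}\label{eq:F}
F=\sum_j\phi_{j,t}F_j,\qquad
F_j(x)=f(y_j)+\int_{[z_j,x]}\beta+\alpha_t(z_j)(x-z_j),
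\end{equation}
off $N_t$.

Let $s'$ be another point of $N$, with associated data $\beta',f',F'$, and
suppose that the domains of $F$ and $F'$ meet. On the intersection of the
two balls of radius $\rho$, we have $\beta'-\beta=dg$ for a smooth function
$g$. Because $K\varepsilon<\rho/4$, this intersection contains the image
under $\psi_t$ of every short path that starts in the common domain of $f$
and $f'$. By \eqref{eq:increment}, the function $f'-f-g\circ\psi_t$ is
constant on that domain. We absorb the constant into $g$. Then
$F_j'=F_j+g$ for all the indices concerned, and therefore
\begin{equation}\label{eq:gauge}
F'=F+g,\qquad\beta'=\beta+dg .
\end{equation}

\underline{Third step}: the estimate. We keep $s$ fixed. The constants
below may depend on $s$, but not on $t$. The Lipschitz constants of
$\theta$, and the constants of the contractions
$\psi_t\circ r_\tau\circ\psi_t^{-1}$ of $N_t$ at $z$, are bounded in $t$.
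For $y$ near $s$, the path $r_\tau(y)$ is short. Hence Lemma
\ref{lem:horn} gives
\begin{equation}\label{eq:key}
f(y')-f(y)=\theta_z\big(\psi_t(y')-\psi_t(y)\big)
+O\big(|y-y'|\,(|y-s|+|y'-s|)\big)
\end{equation}
for $y,y'$ in a neighborhood of $s$ that does not depend on $t$.

Let $x\notin N_t$ be near $z$. Put $R=|x-z|$, so that $D\le R$. If $j$ is
active at $x$, then the segment $[z_j,x]$ has length $O(D)$ and lies within
$O(R)$ of $z$. Therefore
\[
F_j(x)=f(y_j)+\theta_z(x-z_j)+O(DR),\qquad dF_j(x)=\theta_z+O(R).
\]
For two active indices $j$ and $l$, we have $|y_j-y_l|=O(D)$, and
\eqref{eq:key} yields
\[
F_j(x)-F_l(x)=O(DR).
\]
Since $\sum_j d\phi_{j,t}=0$, it follows from \eqref{eq:whitney} that
\begin{equation}\label{eq:dF}
dF(x)=\sum_j\phi_{j,t}\,dF_j+\sum_j(F_j-F_l)\,d\phi_{j,t}=\theta_z+O(R).
\end{equation}
Taking $y=s$ in \eqref{eq:key}, we also get
$F(x)=\theta_z(x-z)+O(R^2)$, both on and off $N_t$. Thus $F$ is
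differentiable at $z$, with differential $\theta_z$.

Apply this last fact to the other points $s'$, and use \eqref{eq:gauge}. We
see that $F$ is differentiable at every point of $N_t$ in its domain, with
differential $\theta$. So \eqref{eq:dF} holds on $N_t$ as well. By
\eqref{eq:gauge}, the forms $dF-\beta$ fit together to a single family
$\gamma_t$ on
\[
W=\{(x,t):\dist(x,N_t)<\delta'\},
\]
and \eqref{eq:dF} gives Property 3.

For fixed $s$, the form $\beta$ is smooth in $x$, and the numbers $f(y_j)$
are continuous in $t$ for the reason given in the proof of Lemma
\ref{lem:periods}. This gives Property 2. Continuity of $\gamma$ at the
points of the trace follows from Property 3. Finally, $F$ is continuous in
$(x,t)$, since $dF$ is and since $F(z)=0$. This proves Property 1.
\end{proof}

\begin{thm}\label{thm:extension}
Let $\omega_t$ be a smooth path of symplectic forms on $M$, and let
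$\psi_t$ be an area preserving Lipschitz isotopy of a tame set
$N\subset M$. Then there is a continuous family of equivalences
\[
\varphi_t:(M,\omega_0,N)\longrightarrow(M,\omega_t,N_t),
\]
defined on a common neighborhood of $N$, such that $\varphi_0$ is the
identity and $\varphi_t|_N=\psi_t$.
\end{thm}

\begin{proof}
Define a continuous time-dependent vector field $X_t$ on $M$, near the
trace, by
\[
\iota_{X_t}\omega_t=\gamma_t|_{TM}.
\]
Let $s\in N$ and put $z(t)=\psi_t(s)$. The velocity $\dot z(t)=v_t(z(t))$ is
tangent to $M$. So Property 3 gives
\[
|X_t(x)-\dot z(t)|\le C'_s\,|x-z(t)|
\]
for $x$ near $z(t)$. Hence $z(t)$ is an integral curve of $X_t$. By
Gronwall's inequality, an integral curve that meets $z(t)$ at some time
agrees with it at all nearby times. Off the trace, $X_t$ is smooth in $x$.
Integral curves are therefore unique, in both directions of time, for all
initial conditions.

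We use two standard facts about continuous vector fields with this
uniqueness property (see \cite[Chapters II and V]{Har}). The flow is
continuous and has an open domain. Moreover, the flows of uniform
approximations of the field converge to it uniformly on compact subsets of
that domain. By the first fact, the flow $\varphi_t$ is defined for
$0\le t\le1$ on a neighborhood of $N$, and it is a homeomorphism onto an
open set, whose inverse is the backward flow. It agrees with $\psi_t$ on
$N$, and the other trajectories avoid the trace. Along those trajectories
the flow is smooth, and Property 1 gives
\begin{equation}\label{eq:moser}
\frac{d}{dt}\,\varphi_t^*\omega_t
=\varphi_t^*\big(d\gamma_t+\dot\omega_t\big)=0 .
\end{equation}

It remains to approximate. Near any point of $W$, write
$\gamma_t=dF_t-\beta_t$ and mollify $F_t$ in $x$. We obtain vector fields
that are smooth in $x$, converge uniformly to $X_t$, and still satisfy
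\eqref{eq:moser}. By the second fact, the flow of $X_t$ over a short time
interval, in either direction, is near that point a uniform limit of
symplectic embeddings. Near each point, $\varphi_t$ and its inverse are
finite composites of such maps.
\end{proof}

When there is no flux, the extension is global.

\begin{cor}
Let $\omega_t=\omega$ be constant, and let $\psi_t$ be a Lipschitz isotopy
of a tame set $N$. Suppose that the cylinder swept out by any loop of $N$
over any time interval has zero symplectic area. Then $\psi_t$ extends to
the flow of a compactly supported hamiltonian on $M$ that is $C^1$ in $x$
and smooth in $x$ off the trace. This flow is a uniform limit of smooth
hamiltonian flows.
\end{cor}

\begin{proof}
The isotopy is area preserving, and $\beta=0$. As in Lemma
\ref{lem:periods}, the integral of $\alpha_t$ over every loop of $N_t$ is
zero. We may thus define $f$ on all of $N$, by integrating from a base point
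in each of its finitely many components. Formula \eqref{eq:F} then defines
$F_t$ on all of $W$. Multiply it by a smooth cutoff function that equals
$1$ near the trace. The preceding proof applies to the resulting
hamiltonian and to its mollifications.
\end{proof}

\section{Symplectic types}

We now apply Theorem \ref{thm:extension} to the examples of Section
\ref{sub:examples}. The constant isotopy gives the relative Darboux
theorem.

\begin{thm}\label{thm:darboux}
Let $N\subset M$ be compact and subanalytic, with singular locus $\Sigma$.
Let $\omega_t$ be a smooth path of symplectic forms whose pullback to
$N_{\reg}$ does not depend on $t$. Then there is an equivalence
\[
\varphi:(M,\omega_0,N)\longrightarrow(M,\omega_1,N)
\]
that fixes $N$ pointwise and is a smooth symplectomorphism off $\Sigma$.
\end{thm}

\begin{proof}
Only the smoothness along $P=N_{\reg}$ remains to be arranged. We do this by
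correcting the form $\gamma_t$ of Proposition \ref{prop:gamma}, which is
now zero at every point of $N$.

Let $\pi$ be the orthogonal projection onto $P$ of a thin tubular
neighborhood of $P$ in $\R^m\setminus\Sigma$. On this neighborhood, put
\[
G_t(x)=\int_{[\pi(x),x]}\gamma_t .
\]
In terms of a local expression $\gamma_t=dF_t-\beta_t$, we have
\[
G_t(x)=F_t(x)-F_t(\pi(x))-\int_{[\pi(x),x]}\beta_t .
\]
The function $F_t|_P$ is smooth, because its differential is the pullback
of $\beta_t$. Hence $G_t$ is $C^1$, it is smooth off $P$, and
$\gamma_t-dG_t$ is smooth in $x$. Since $\gamma_t$ is continuous and is zero
at the points of $P$, both $G_t$ and $dG_t$ are zero there.

Choose a locally finite partition of unity $\chi_i$, $i\ge1$, on $P$ with
compact supports. Choose also a smooth function $\kappa$ that equals $1$
near $0$ and is supported in $(-1,1)$. Put
\[
G_{i,t}(x)=\chi_i(\pi(x))\,\kappa\big(|x-\pi(x)|/\varepsilon_i\big)\,G_t(x).
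\]
On the support of this function, $dG_t=o(1)$ and $G_t=o(\varepsilon_i)$ as
$\varepsilon_i\to0$, uniformly in $t$. So we can choose
$\varepsilon_i<2^{-i}$ such that $G_{i,t}$ has compact support in the tube
and
\[
|G_{i,t}(x)|+|dG_{i,t}(x)|\le2^{-i}\min\big(1,\dist(x,\Sigma)\big).
\]
The sum $G'_t=\sum_iG_{i,t}$ converges in $C^1$, is locally finite off
$\Sigma$, and equals $G_t$ near $P$. Thus $\gamma_t-dG'_t$ is smooth in $x$
off $\Sigma$ and is zero at the points of $N$. It still has Property 1. It
has Property 3 at the points of $P$ because it is smooth there, and at the
points of $\Sigma$ because $|dG'_t|\le\dist(\cdot,\Sigma)$. The proof of
Theorem \ref{thm:extension}, applied to this form, gives the result.
\end{proof}

For germs, the path can be omitted from the hypotheses.

\begin{cor}
Let $(N,0)$ be the germ of a closed subanalytic set in $\R^{2n}$. The germs
of symplectic forms with a given pullback to $N_{\reg}$ fall into finitely
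many classes under the equivalences of Theorem \ref{thm:darboux}.

If $(N,0)\subset\CC^{2n}$ is complex analytic, then the real parts of all
holomorphic symplectic germs with a given pullback to $N_{\reg}$ lie in one
class. In particular, two complex lagrangian germs in $\CC^{2n}$ that are
isomorphic as reduced analytic spaces are equivalent.
\end{cor}

\begin{proof}
The germs of closed $2$-forms with the given pullback form an affine space.
Their values at $0$ form a finite-dimensional affine space $A$, and the
evaluation map has an affine section. Let $A^\times\subset A$ be the open
set of nondegenerate forms. If the values of two germs lie in the same
component of $A^\times$, then the germs are joined by a path of symplectic
germs with the same pullback: use the section, together with two straight
segments on which the value at $0$ is constant. Apply Theorem
\ref{thm:darboux} to the intersection of $N$ with a small closed ball.

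The set $A^\times$ is semialgebraic, so it has finitely many components. In
the holomorphic case, it is the complement of the zero set of a complex
polynomial, so it is connected. For the last statement, recall that an
isomorphism between two analytic germs in $\CC^{2n}$ extends to a
biholomorphic germ of $\CC^{2n}$.
\end{proof}

Next, we show that an isotropic set does not change along a stratum.

\begin{thm}\label{thm:product}
Let $\omega$ be an analytic symplectic form on $M$, with $\dim M=2n$, and let
$\Lambda\subset M$ be compact, subanalytic and isotropic. Then $\Lambda$ has
a finite subanalytic stratification with the following property. At each
point $s$ of a stratum of dimension $k$, the germ of $(M,\omega,\Lambda)$ is
equivalent to the germ at the origin of
\[
\R^k\times\Lambda'\subset T^*\R^k\times\R^{2n-2k},
\]
where $\R^k$ is the zero section and $\Lambda'$ is a subanalytic isotropic
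germ.
\end{thm}

\begin{proof}
Take a Lipschitz stratification of $\Lambda$. Its strata are isotropic by
Proposition \ref{prop:loops}. So there are analytic Darboux coordinates
$(q,p,w)\in\R^k\times\R^k\times\R^{2n-2k}$, centered at $s$, in which the
vectors $\partial_{q_i}$ span the tangent space of the stratum at $s$. We
work in these coordinates. There are Lipschitz vector fields
$e_1,\dots,e_k$ on $\Lambda$, tangent to the strata, with
$e_i(0)=\partial_{q_i}$. After taking linear combinations with Lipschitz
coefficients, we may assume that $dq_j(e_i)=\delta_{ij}$ near $0$.

Extend $e_i$ to a Lipschitz field on the chart, and put
$\theta=\iota_{e_i}\omega$. The velocity of a path in $\Lambda$ is almost
everywhere tangent to a stratum. Hence the integral of $\theta$ along every
such path is zero. Lemma \ref{lem:horn}, with $f=0$, now gives
\[
|p_i(y')-p_i(y)|\le C\,|y-y'|\,(|y|+|y'|)
\]
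for $y,y'\in\Lambda$ near $0$. It follows that
\begin{equation}\label{eq:graph}
|y-y'|\le2\big(|q(y)-q(y')|+|w(y)-w(y')|\big)
\end{equation}
on a compact subanalytic neighborhood $V$ of $0$ in $\Lambda$. Put
$\Lambda'=w(V\cap\{q=0\})$. This set is subanalytic. It is isotropic by
Proposition \ref{prop:loops}, since $w$ has a Lipschitz inverse on it and
$dq$ vanishes along that inverse.

Let $N$ be a much smaller compact subanalytic neighborhood of $0$ in
$\Lambda$. For $y=(q,p,w)\in N$, regard the $q_i$ as constants, and let
\[
y(t)=\big(tq,\,p(t),\,w(t)\big)\in V,\qquad0\le t\le1,
\]
be the trajectory of $E=\sum_iq_ie_i$ with $y(1)=y$. Define
\[
\Psi_t(y)=\big(q,\;t\,p(t),\;w(t)\big).
\]
Then $\Psi_1$ is the inclusion, and $\Psi_t(0)=0$. The velocity
\[
\dot\Psi_t(y)=\Big(0,\;p(t)+t\,dp\big(E(y(t))\big),\;dw\big(E(y(t))\big)\Big)
\]
is a Lipschitz function of $q$ and $y(t)$. By \eqref{eq:graph}, these are in
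turn Lipschitz functions of $\Psi_t(y)$, uniformly in $t$. So $\Psi_{1-t}$ is
a Lipschitz isotopy.

Let $c$ be a small loop in $N$, and let $c_t$ be its image under
$y\mapsto y(t)$. By (b), the loop $c_t$ is null-homotopic in $V$, so it has
zero area. For $t>0$, the loop $\Psi_t\circ c$ is the image of $c_t$ under the
linear symplectic map $(q,p,w)\mapsto(q/t,tp,w)$. Hence it has zero area as
well, and by continuity this also holds at $t=0$. The isotopy is therefore
area preserving.

Finally, $\Psi_0(N)$ is contained in $\R^k\times\{0\}\times\Lambda'$, and it
contains a neighborhood of the origin in this set. Indeed, let $q$ and
$w\in\Lambda'$ be small. The point $(0,p,w)\in V$ over $w$ is small by
\eqref{eq:graph}, and the time one flow of $E$ carries it to a point $y\in N$
with $\Psi_0(y)=(q,0,w)$. Theorem \ref{thm:extension} extends $\Psi_0$ to the
required equivalence.
\end{proof}

We turn to families.

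\begin{thm}\label{thm:finite}
Let $B\subset\R^k$ be bounded and subanalytic, and let $\omega_b$ be a family
of symplectic forms on $M$ that depends smoothly on $b$ in a neighborhood of
$B$. Let $Z\subset\Lambda\subset M\times B$ be relatively compact subanalytic
subsets of $M\times\R^k$. Assume that each fiber $\Lambda_b$ is compact and
isotropic for $\omega_b$. Then $B$ has a finite subanalytic partition such
that, for $b$ and $b'$ in the same piece, there is an equivalence
\[
(M,\omega_b,\Lambda_b)\longrightarrow(M,\omega_{b'},\Lambda_{b'})
\]
that is bi-Lipschitz on $\Lambda_b$ and maps $Z_b$ onto $Z_{b'}$.
\end{thm}

\begin{proof}
We use induction on $d=\dim B$, the case $d=0$ being trivial. Let $Y$ be the
closure of $\Lambda$. Choose a Lipschitz stratification of $Y$ compatible with
$\Lambda$ and $Z$. By Hardt's triviality theorem and Sard's theorem for
subanalytic maps (see \cite{DM}), there is a subanalytic $d$-dimensional
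manifold $B'\subset B$, open in the closure of $B$ and with
$\dim(B\setminus B')<d$, over which $Y$ coincides with $\Lambda$ and every
stratum projects submersively to $B'$. The induction hypothesis applies to
$B\setminus B'$. Since $B'$ has finitely many components, it is enough to
consider two points $b,b'$ in one of them.

Choose a compactly supported smooth vector field $\xi$ on $B'$ with a
trajectory $b(t)$ such that $b(0)=b$ and $b(1)=b'$. Near each point of $Y$
over $B'$, there are $d$ Lipschitz vector fields, tangent to the strata, whose
projections form a basis of the tangent space of $B'$. A combination of them
with Lipschitz coefficients lifts $\xi$. The part of $Y$ over the support of
$\xi$ is compact, so a finite partition of unity gives a Lipschitz lift of
$\xi$ to $Y$ that is tangent to the strata.

The flow of this lift defines a Lipschitz isotopy $\psi_t$ of $\Lambda_b$ with
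$\psi_t(\Lambda_b)=\Lambda_{b(t)}$ and $\psi_t(Z_b)=Z_{b(t)}$. By Section
\ref{sub:examples}, it is area preserving for the path $\omega_{b(t)}$. Now
apply Theorem \ref{thm:extension}.
\end{proof}

\begin{cor}\label{cor:degree}
Fix $n$ and $d$. Up to equivalence, there are only finitely many isotropic
germs at the origin of $\R^{2n}$, or of $\CC^{2n}$, that are defined by
polynomial equations of degree at most $d$.
\end{cor}

\begin{proof}
Each such germ is the zero set of one real polynomial $Q$ of degree at most
$2d$, with coefficients bounded by $1$ and with $Q(0)=0$. Let $B$ be the set of
pairs $b=(Q,R)$, with $0<R\le1$, for which
\[
\Lambda_b=\{x:Q(x)=0,\ |x|\le R\}
\]
is isotropic. Isotropy can be tested at the points where $\Lambda_b$ is a $C^1$
submanifold. This is a first-order condition, so $B$ is semialgebraic. Apply
Theorem \ref{thm:finite} with $Z_b=\{0\}$.
\end{proof}

Our equivalences are smooth off the given set and bi-Lipschitz on it. The
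following example shows that they cannot be made bi-Lipschitz on a
neighborhood.

\begin{prop}\label{prop:sharp}
Let $N\subset\R^2$ be the curve $y(y-x^2)(y+x^4)=0$. If a bi-Lipschitz germ of
$(\R^2,0)$ preserves $N$ and multiplies areas by a constant $a>0$, then $a=1$.
\end{prop}

\begin{proof}
Near the origin, the complement of $N$ has six components. Two are the horns
$0<y<x^2$, and two are the horns $-x^4<y<0$. Within distance $R$ of the origin,
these have areas of order $R^3$ and $R^5$, respectively, while the other two
components have areas of order $R^2$. The germ $\varphi$ preserves these orders.
The two halves of the $x$-axis are the only branches of $N$ that border two
horns. So, after composing with $(x,y)\mapsto(-x,y)$ if necessary, we may assume
that $\varphi$ preserves the positive half-axis and each of the two horns
adjacent to it.

Write $\varphi(x,0)=(g(x),0)$ for $x>0$, so that $g(x)$ is comparable to $x$. The
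vertical segment that crosses either horn at abscissa $x$ has length $O(x^2)$.
Its image is thus an arc that crosses the same horn within $O(x^2)$ of
$(g(x),0)$. Comparing the areas cut off by the segment and by its image, we find
\[
a\,\frac{x^3}{3}=\frac{\big(g(x)+O(x^2)\big)^3}{3},\qquad
a\,\frac{x^5}{5}=\frac{\big(g(x)+O(x^2)\big)^5}{5}.
\]
Hence $g(x)/x$ tends both to $a^{1/3}$ and to $a^{1/5}$, and $a=1$.
\end{proof}

The forms $a\,dx\wedge dy$ with $a>0$ all vanish on $N$, and any two of them are
joined by a path of such forms. So Theorem \ref{thm:darboux} is false for
bi-Lipschitz maps, and in particular for $C^1$ diffeomorphisms, even if $N$ is
only required to be preserved as a set. After rescaling $y$, the same example
shows that the lagrangian curves
\[
y(y-ax^2)(y+ax^4)=0,\qquad a>0,
\]
are pairwise inequivalent under bi-Lipschitz symplectic germs. Thus Corollary
\ref{cor:degree} has no bi-Lipschitz version either.

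\end{document}
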